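\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\comi}[1]{\langle#1\rangle}
\newcommand{\rms}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Large oscillations for the non-cutoff Boltzmann equation]
{Global smooth solutions to the non-cutoff Boltzmann equation with large oscillations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions to the non-cutoff Boltzmann equation on the three-dimensional torus from data that may have large amplitude, large relative entropy and vacuum. For hard potentials with mild angular singularity, we assume only that $0\le F_0\le M\comi v^{-q}$ and that $F_0$ lies within $M^{-K}$, in $H^{-1}_{x,v}$, of the initial value of a reference solution. The amplitude $M$ is arbitrarily large, and the reference can be any nonzero spatially homogeneous Schwartz solution. The solution is smooth after the time $M^{-9}$ and converges to equilibrium. This answers a question of Duan, Li and Liu on data with large oscillations. It also gives global regularity for every positive Schwartz datum at large Knudsen number. The underlying a priori estimate holds for strong angular singularity as well. The proof converts weak smallness into $L^2$ smallness by averaging over Galilean transformations, and then into uniform smallness by a De Giorgi iteration that needs no lower bound on the density.
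\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two global theories for the spatially inhomogeneous Boltzmann equation without angular cutoff. Data with finite mass, energy and entropy generate renormalized solutions with a defect measure, by the extension due to Alexandre--Villani \cite{AV} of the DiPerna--Lions theory \cite{DL}. This theory gives no smoothness. Data close to a Maxwellian generate unique smooth solutions, by AMUXY \cite{AMUXY} and Gressman--Strain \cite{GS}. The norm in which closeness is measured has since been weakened, notably in two ways.
\begin{itemize}
\item Duan--Liu--Sakamoto--Strain \cite{DLSS} treated small perturbations in the Wiener algebra. Duan--Li--Liu \cite{DLL} proved that these solutions are Gevrey smooth at positive times, and Chen--Li--Xu \cite{CLX} improved the index.
\item Alonso--Morimoto--Sun--Yang \cite{AMSY} and Silvestre--Snelson \cite{SS} treated small perturbations in polynomially weighted $L^\infty$ spaces.
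\end{itemize}
In all these results the hydrodynamic fields are uniformly close to constants from the start. In \cite[Section 1.3]{DLL} it was asked whether existence and regularity can be obtained, with no assumption on the solution, for data with large oscillations in the space variable. The model was the cutoff theory \cite{DHWY,DKL}, where the amplitude is large and the relative entropy is small.

In this paper we answer that question for hard potentials with mild angular singularity, and we also remove the smallness of the entropy. We show that global regularity is stable under perturbations that are small only in a \emph{negative} Sobolev norm, with a threshold that is a fixed power of the amplitude.

\subsection{Boltzmann equation}
Let $\T^3=\R^3/(2\pi\mathbb Z)^3$. We study
\begin{equation}\label{B}
\CT F:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
for $F(t,x,v)\ge0$ with $(x,v)\in\T^3\times\R^3$. The collision operator is
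\[
Q(g,h)(v)=\int_{\R^3}\int_{\mathbb S^2}B\,(g'_*h'-g_*h)\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\]
with the usual shorthand $h'=h(v')$, $g_*=g(v_*)$ and $g_*'=g(v_*')$. The kernel is $B=|v-v_*|^\gamma b(\cos\theta)$, where $\theta$ is the angle between $v-v_*$ and $\sigma$. It is supported in $0<\theta\le\pi/2$, and we always assume
\begin{equation}\label{kern}
C_b^{-1}\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le C_b\theta^{-1-2s},\qquad
0<\gamma\le1,\quad 0<s<1,\quad\gamma+2s\le2.
\end{equation}
Inverse power laws have $\gamma=1-4s$, so all those with hard potentials satisfy $s<1/4$.

\subsection{Norms, spaces and results}
Put $\comi v=(1+|v|^2)^{1/2}$, $W_\ell=\comi v^{-\ell}$ and $\norm h_\ell=\sup\comi v^\ell|h|$. The supremum includes $x$ when $h$ depends on it. We write $\hat h(k,\xi)$ for the Fourier transform in $(x,v)$, and
\[
\norm h_{H^{-1}}^2=\sum_{k\in\mathbb Z^3}\int_{\R^3}\frac{|\hat h(k,\xi)|^2}{1+|k|^2+|\xi|^2}\,d\xi .
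\]
A smooth function of $(x,v)$ is \emph{Schwartz} if all its derivatives have finite norms $\norm\cdot_\ell$ for all $\ell$. A smooth solution $F\ge0$ is \emph{regular} on a time interval if these norms of all its derivatives are locally bounded in time. A \emph{weak solution} is a function $F\ge0$ with $\norm{F(t)}_8$ bounded which satisfies \eqref{B} in distributions, with
\begin{equation}\label{weak}
(Q(g,h),\psi)_{L^2_v}=\iint g_*h\int_{\mathbb S^2}B\,(\psi'-\psi)\,d\sigma\,dv_*dv .
\end{equation}
We say that $F$ has \emph{hydrodynamic bounds} if, for some positive constants and all $(t,x)$,
\begin{equation}\label{H}
\rho_F:=\int F\,dv\ge m_0,\qquad \int\comi v^2F\,dv\le m_1,\qquad\int F\log F\,dv\le m_1 .
\end{equation}
A \emph{reference solution} is a regular solution on $[0,\infty)$ with hydrodynamic bounds. Maxwellians are examples.

\begin{theorem}\label{main}
Assume \eqref{kern} with $s<1/2$. There are $q,K>0$, depending only on the kernel, with the following property. For every reference solution $G$ and every $\eta>0$ there is $M_0$ such that, if $M\ge M_0$ and the measurable function $F_0$ satisfies
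\begin{equation}\label{data}
0\le F_0\le M\comi v^{-q},\qquad \norm{F_0-G(0)}_{H^{-1}}\le M^{-K},
\end{equation}
then \eqref{B} has a global weak solution $F$ for which the following hold.
\begin{enumerate}[(i)]
\item $F$ is regular on $[M^{-9},\infty)$, and
\[
\sup_{t\le M^{-9}}\norm{F(t)}_q\le4M,\qquad\sup_{t\ge M^{-9}}\norm{F(t)-G(t)}_{q/2}\le\eta .
\]
As $t\to\infty$, $F(t)$ converges in the Schwartz topology to the Maxwellian with the mass, momentum and energy of $F_0$.
\item If $\gamma<1$ and $F_0$ has a positive lower bound on some ball of $\T^3\times\R^3$, then $F$ is regular on $(0,\infty)$.
\item If $F_0$ is Schwartz and positive, then $F$ is regular on $[0,\infty)$, and it is the only regular solution.
\end{enumerate}
Moreover, every nonzero Schwartz function $G_0(v)\ge0$ is the initial value of a reference solution.
\end{theorem}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main} on the kernel, the following hold.
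\begin{enumerate}[(a)]
\item \emph{(Large amplitude.)} Let $\mu$ be a Maxwellian and let $M$ be large. Theorem \ref{main} applies to every $F_0$ with
\[
0\le F_0\le M\comi v^{-q},\qquad \mathcal H(F_0|\mu):=\iint\Big(F_0\log\frac{F_0}\mu-F_0+\mu\Big)dxdv\le M^{-5K}.
\]
\item \emph{(Large oscillations.)} Let $G_0(v)\ge0$ be a nonzero Schwartz function and let $N\in\mathbb N$ be large. Theorem \ref{main} applies to $F_0=g(Nx,v)$ for every measurable $g\ge0$ whose average in $x$ is $G_0$ and which satisfies $\norm g_q\le N^{1/(K+2)}$.
\item \emph{(Large Knudsen number.)} For every positive Schwartz function $g(x,v)$ and every sufficiently small $\nu>0$, the datum $\nu g$ generates a global regular solution.
\end{enumerate}
\end{corollary}

Part (a) is the statement asked for in \cite{DLL}. In part (b), $F_0$ can vanish on most of the torus, and its density, its relative entropy and its $L^p$ norms for $p>1$ can all tend to infinity with $N$. In part (c), $g$ need not be close to any Maxwellian or to any homogeneous state.

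The condition $s<1/2$ is used only to construct local solutions. The a priori estimate does not need it.

\begin{theorem}\label{apriori}
Assume \eqref{kern}. There are $q,K>0$, depending only on the kernel, such that for every reference solution $G$ and every $\eta>0$ there is $M_0$ with the following property. If $M\ge M_0$ and $F$ is a regular solution on $[0,T)$, $T\le\infty$, whose initial value satisfies \eqref{data}, then for $t<T$
\[
\norm{F(t)}_q\le2M\quad\text{if }t\le M^{-9},\qquad\norm{F(t)-G(t)}_{q/2}\le\eta\quad\text{if }t\ge M^{-9}.
\]
\end{theorem}

We do not prove existence for $s\ge1/2$, nor uniqueness for merely measurable data. The exponents $q$ and $K$ are not optimized.

\subsection{Related literature on large data}
With angular cutoff, Duan--Huang--Wang--Yang \cite{DHWY} obtained global solutions of large amplitude under smallness conditions that include the relative entropy; see also Duan--Ko--Lee \cite{DKL}. Earlier, Arkeryd--Esposito--Pulvirenti \cite{AEP} treated weakly inhomogeneous data and large mean free paths. These works use the splitting of $Q$ into gain and loss terms, which are both infinite under \eqref{kern}.

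Without cutoff, Imbert--Silvestre \cite{IS} proved that \eqref{H} implies bounds on all derivatives. Their theorem is an essential input here, and our task is to verify its hypothesis. He--Jiang \cite{HJ} proved local well-posedness for hard potentials, and the stability of global smooth solutions, in weighted Sobolev spaces. Local solutions with polynomial decay are also constructed by Li--Li--Xu \cite{LLX} for hard potentials, and by Henderson--Snelson--Tarfulea \cite{HST3} for soft potentials and bounded data. To our knowledge, no earlier global regularity theorem for \eqref{B}--\eqref{kern} allows the perturbation to be small only in a weak topology. For the analogous question for the Navier--Stokes equations, see Bahouri--Chemin--Gallagher \cite{BCG}.

\subsection{Strategy of the proof}
Let $f=F-G$. The principal part of the equation for $f$ is modelled by
\[
\CT f+\rho_F(t,x)(-\Delta_v)^sf=0 .
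\]
Here $\rho_F$ is rough, it can vanish, and it can be as large as $M$. We use repeatedly that it is a velocity average.

A maximum principle first gives $\norm{F(t)}_q\le2M$ for $t\lesssim1/M$. Barrier arguments of this kind go back to Silvestre \cite{Sil} and Imbert--Mouhot--Silvestre \cite{IMS}; see also \cite{HST3,GHS}.

On a much shorter interval $(0,\delta)$, velocity averaging \cite{GLPS} shows that the coefficient is close to $\rho_G$ outside a small set. Dissipation and hypoellipticity \cite{Bou} then remove the frequencies of $f$ above the kinetic scale, at which $|\xi|\sim\delta^{-1/(2s)}$. We must also show that the frequencies below this scale are not excited. For this we average $f$ over small translations and Galilean boosts. These are symmetries of \eqref{B}, so no commutator appears, and the remaining error involves $f$ through its velocity averages. It follows that $f$ becomes small in $L^2$.

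Next we run a De Giorgi iteration, as in \cite{GIMV,AMSY} but without assuming ellipticity. Where the diffusion degenerates, $F$ lacks mass, so a velocity average of the truncated function is large. An averaging lemma shows that the measure of this set is superlinear in the quantity being iterated. The degenerate set can therefore be discarded at each step, and $f$ becomes uniformly small. Every loss up to this point is a power of $M$.

Finally, $F$ follows $G$ until both are near a Maxwellian. From then on we combine \cite{IS} with the $H$-theorem, in the spirit of \cite{SS}.

\subsection{Arrangement of the paper}
Section \ref{sec2} collects the known results and the estimates on $Q$ that we need. Sections \ref{sec3} and \ref{sec4} contain the two main steps, from weak to $L^2$ smallness and from $L^2$ to uniform smallness. The theorems are proved in Section \ref{sec5}. The appendix, Section \ref{secapp}, constructs local solutions.

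\section{Preliminaries}\label{sec2}

We begin with the known results. The first is \cite[Theorem 1.2]{IS} together with its corollary on convergence to equilibrium, which rests on Desvillettes--Villani \cite{DV}. The kernels in \cite{IS} are not restricted to $\theta\le\pi/2$, but the two conventions are equivalent by the symmetry $\sigma\mapsto-\sigma$.

\begin{proposition}[\cite{IS}]\label{IS}
Let $F$ be a regular solution on $(t_0,t_1)$ that satisfies \eqref{H}. For all $\delta,\ell>0$ and every derivative $\partial^\alpha$, we have $\norm{\partial^\alpha F(t)}_\ell\le C$ for $t_0+\delta\le t<t_1$. The constant depends only on $\delta,\ell,\alpha,m_0,m_1$ and the kernel. If $t_1=\infty$, then $F(t)$ converges in the Schwartz topology to the Maxwellian with the same mass, momentum and energy.
\end{proposition}

The second is a consequence of the main theorem of \cite{HST2}. It is used only for Theorem \ref{main}(ii).

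\begin{proposition}[\cite{HST2}]\label{HST}
Let $\gamma<1$. Let $F$ be a regular solution on $[0,T]$ with $\int\comi v^2F\,dv\le m_1$, and suppose that $F(0)\ge\delta>0$ on a ball of $\T^3\times\R^3$. For $0<t_0<T$, the density $\rho_F$ has a positive lower bound on $[t_0,T]\times\T^3$ that depends only on $t_0,T,m_1,\delta$, the ball and the kernel.
\end{proposition}

We also use two cases of the upper bound \cite[Theorem 1.1]{He}. With norms in $v$,
\begin{equation}\label{He}
\begin{aligned}
\norm{Q(g,h)}_{H^{-2s}}&\le C\norm{\comi v^4g}_{L^2}\norm{\comi v^2h}_{L^2},\\
\norm{Q(g,h)}_{L^2}&\le C\norm{\comi v^4g}_{L^2}\norm{\comi v^2h}_{H^{2s}}.
\end{aligned}
\end{equation}
The cancellation lemma of \cite{ADVW} gives
\begin{equation}\label{cancel}
Q(g,h)=L_gh+a_gh,\qquad L_gh=\iint Bg_*'(h'-h)\,d\sigma dv_*,\qquad a_g=c_b\,g*|\cdot|^\gamma,
\end{equation}
with $c_b>0$. Consequently
\begin{equation}\label{energy}
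2(Q(g,h),h)_{L^2_v}=-D_g(h)+\int a_gh^2dv,\qquad D_g(h):=\iiint Bg_*(h'-h)^2\,d\sigma dv_*dv .
\end{equation}
Finally, \cite[Corollary 3]{ADVW} states that, for $g\ge0$ and with Fourier transforms in $v$,
\begin{equation}\label{ADVW}
\iiint b\,g_*(h'-h)^2\ge c\int|\hat h(\xi)|^2\int_{\mathbb S^2}b\Big(\frac\xi{|\xi|}\cdot\sigma\Big)\big(\hat g(0)-|\hat g(\xi^-)|\big)\,d\sigma d\xi,
\end{equation}
where $\xi^-=(\xi-|\xi|\sigma)/2$.

\subsection{Pointwise estimates}
In this subsection we also allow the truncated kernels
\begin{equation}\label{trunc}
B_n=\Phi(|v-v_*|)\,b\,\one_{\theta\ge1/n},\qquad\Phi(r)=\min\{r,n\}^\gamma,\qquad2\le n\le\infty .
\end{equation}
All constants are uniform in $n$. We put $\varphi(v)=\Phi(\comi v)$, and we write $b$ for the truncated angular part.

We recall the two forms of the Carleman representation; see for instance \cite{Sil}. Let $z=v_*'$, $r=|v-z|$ and $p=\tan(\theta/2)\le1$. Then $v'=v+rp\,\omega$ for a unit vector $\omega\perp v-z$, and with $d\sigma=\sin\theta\,d\theta d\omega$,
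\begin{equation}\label{Car1}
Q(g,h)(v)=\int g(z)\int b\,\big[Jh(v')-\Phi(r)h(v)\big]\,d\sigma dz,\qquad\Phi(r)\le J\le(1+p^2)^2\Phi(r).
\end{equation}
Here $J=(1+p^2)^{3/2}\Phi(r\sqrt{1+p^2})$. In the other order of integration, the gain term is
\begin{equation}\label{Car2}
4\int\frac{h(v')}{|v'-v|}\int_{z-v\perp v'-v,\ |z-v|\ge|v'-v|}\frac{B_n\,g(z)}{|z-v'|}\,dz\,dv',
\end{equation}
where the relative speed is $|z-v'|$ and $p=|v'-v|/|z-v|$.

For $|v|>2$, let $Q^\sharp(g,h)(v)$ be the part of the gain term in which $|v'|<|v|/2$. For $|v|\le2$, let $Q^\sharp=0$. Put $Q^\flat=Q-Q^\sharp$. If $g\ge0$, and if $h_1\le h_2$ with equality at $v$, then $Q^\flat(g,h_1)(v)\le Q^\flat(g,h_2)(v)$.

\begin{lemma}\label{point}
There are $c_0>0$ and numbers $\eps_\ell$, tending to $0$ as $\ell\to\infty$, such that for $\ell\ge8$
\begin{align}
|Q^\sharp(g,h)|&\le\norm g_\ell\big(\eps_\ell\,\varphi\norm h_{L^1}+C_\ell\norm h_8\big)W_\ell,\label{p1}\\
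|Q^\flat(g,h)|&\le C_\ell\norm g_8\big(\norm h_{\ell+3}+\norm{\nabla^2h}_{\ell+3}\big)W_\ell,\label{p2}\\
Q^\flat(F,W_\ell)&\le\big(-c_0\rho_F\varphi+C_\ell\norm F_8\big)W_\ell\qquad\text{if }F\ge0\text{ and }\ell\ge24.\label{p3}
\end{align}
If $s<1/2$, then with $\ell^*=\ell+2/(1-2s)$ we also have
\begin{equation}\label{p4}
|Q^\flat(g,h)|\le C_\ell\norm g_8\big(\norm{\nabla h}_\ell+\norm h_{\ell^*}\big)W_\ell .
\end{equation}
\end{lemma}

\begin{proof}
(a) In \eqref{Car2} write $z=v+|v'-v|\zeta$, where $\zeta$ lies in a plane and $|\zeta|\ge1$. When $|v'|<|v|/2$ we have $B_n\le C\varphi|\zeta|^5$. Hence
\[
|Q^\sharp(g,h)(v)|\le C\varphi\int_{|v'|<|v|/2}|h(v')|\int_{|\zeta|\ge1}|\zeta|^4|g(z)|\,d\zeta dv'.
\]
By orthogonality, $|z|^2=|v|^2+r^2+2v'\cdot(z-v)$. If $|v'|\le|v|/10$, this gives $\comi z^2\ge\comi v^2(1+|\zeta|^2/4)$. The inner integral is then at most
\[
\norm g_\ell W_\ell\int_{|\zeta|\ge1}|\zeta|^4(1+|\zeta|^2/4)^{-\ell/2}d\zeta,
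\]
and the last integral tends to $0$ as $\ell\to\infty$. If $|v|/10<|v'|<|v|/2$, then $|z|^2\ge(|v|^2+r^2)/2$, and the inner integral is at most $C_\ell\norm g_\ell W_\ell$. Since $\varphi\int_{|v'|>|v|/10}|h|\le C\norm h_8$, we obtain \eqref{p1}.

(b) Suppose that $|v|\le2$ or $rp\le|v|/2$. Then $Q^\flat$ retains the whole circle of $\omega$, and the first order Taylor term of $h$ has mean zero. In the remaining case $rp>1$. In both cases the $\omega$-average of the retained part of the bracket in \eqref{Car1} is bounded by
\begin{equation}\label{taylor}
C\comi r^3p^2\sup_{\comi{v'}\ge\comi v/3}\big(|h|+|\nabla^2h|\big)(v').
\end{equation}
This proves \eqref{p2}. For \eqref{p4} we use instead, in the first case,
\[
|h(v')-h(v)|\le C_\ell\min\big\{rp\norm{\nabla h}_\ell W_\ell,\ \norm h_{\ell^*}W_{\ell^*}\big\}.
\]
When $s<1/2$ we have $\int b\min\{\alpha p,\beta\}\,d\sigma\le C\alpha^{2s}\beta^{1-2s}$. The remaining angles satisfy $\int_{rp>1}b\,d\sigma\le Cr^{2s}$. Since $W_\ell^{2s}W_{\ell^*}^{1-2s}=W_{\ell+2}$, we get
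\[
|Q^\flat(g,h)|\le C_\ell\big(\norm{\nabla h}_\ell+\norm h_{\ell^*}\big)W_{\ell+2}\int|g(z)|\comi r^2dz,
\]
which gives \eqref{p4}.

(c) For $|v|\le2$, \eqref{p3} follows from \eqref{taylor}. Let $|v|>2$, and let $\epsilon\le1/10$ depend on $\ell$. By \eqref{taylor}, the region $|z|>\epsilon|v|$ contributes at most $C_\ell\norm F_8W_\ell$. We also have $\varphi\int_{|z|>\epsilon|v|}F\le C_\ell\norm F_8$.

For $|z|\le\epsilon|v|$ we have $1/2\le r/\comi v\le2$ and
\[
\comi{v'}^2=\comi v^2+r^2p^2+2rp\,z\cdot\omega .
\]
In particular $|v'|\ge|v|/2$. The last term has mean zero in $\omega$, so the mean of $W_\ell(v')/W_\ell(v)$ is at most $(1+p^2/4)^{-\ell/2}+C_\ell\epsilon^2p^2$. For $\ell\ge24$ the first summand is at most $(1+p^2)^{-3}$. Thus, for small $\epsilon$, the mean of the bracket in \eqref{Car1} is at most $-p^2\Phi(r)W_\ell/4$. Integration in $\theta$ and $z$ gives \eqref{p3}.
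\end{proof}

We fix $\ell_0\ge24$ such that $\eps_\ell\le c_0/4$ for all $\ell\ge\ell_0$. Applying \eqref{p1} with $\ell+1$ in place of $\ell$ gives
\begin{equation}\label{p5}
|Q^\sharp(g,h)|\le C_\ell\norm g_{\ell+1}\norm h_8W_\ell .
\end{equation}

\begin{lemma}\label{max}
Let $F$ and $G$ be regular solutions, let $f=F-G$ and let $\ell\ge\ell_0$. For almost every $t$,
\begin{align}
\frac d{dt}\norm F_\ell&\le C_\ell\norm F_8\norm F_\ell,\label{m1}\\
\frac d{dt}\norm f_\ell&\le C_\ell\big(\norm F_8+\norm G_{\ell+3}+\norm{\nabla_v^2G}_{\ell+3}+\norm f_{\ell+1}\big)\norm f_\ell .\label{m2}
\end{align}
The term $\norm f_{\ell+1}$ may be omitted at those times when $\int|f|\,dv\le\rho_F$ for all $x$.
\end{lemma}

\begin{proof}
The norms are locally Lipschitz in time, and the suprema are attained. At an extremal point the $x$-gradient vanishes, so it suffices to bound the collision terms there.

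Let $N=\norm F_\ell$. At a point where $F=NW_\ell$ we have $Q(F,F)\le NQ^\flat(F,W_\ell)+Q^\sharp(F,F)$. Then \eqref{p3} and \eqref{p1} give \eqref{m1}.

Next let $N=\norm f_\ell$. We have $\CT f=Q(F,f)+Q(f,G)$, as well as $F\le G+|f|$ and $G\le F+|f|$. At a point where $\pm f=NW_\ell$, therefore,
\[
\pm\CT f\le NQ^\flat(F,W_\ell)+Q^\sharp(|f|,F)+2Q^\sharp(|f|,|f|)+Q^\sharp(G,|f|)+|Q^\flat(f,G)|.
\]
The last two terms are bounded by \eqref{p5} and \eqref{p2}. In the bound \eqref{p1} for the second term, the part containing $\varphi$ is absorbed by the negative term of \eqref{p3}. The same is true for the third term if $\int|f|\,dv\le\rho_F$. In general we bound the third term by \eqref{p5}.
\end{proof}

\subsection{Two estimates in weak norms}
The next lemma shows that $Q(g,\cdot)$ is small, at its natural order $2s$, when $g$ is only weakly small.

\begin{lemma}\label{weaknorm}
There is $\vartheta\in(0,1)$, depending only on $\gamma$ and $s$, with the following property. Let $M,\Lambda\ge1$, let $\norm g_8,\norm h_8\le M$, and let $|\nabla^j\psi|\le\Lambda^j$ for $j=0,1,2$. Then
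\[
|(Q(g,h),\psi)_{L^2_v}|\le CM^2\Lambda^{2s}\norm g_{H^{-1}_v}^\vartheta .
\]
\end{lemma}

\begin{proof}
Let $w=v-v_*$ and $\Psi(v,v_*)=\int B(\psi'-\psi)\,d\sigma$. The azimuthal mean of $\psi'-\psi$ is bounded by $C\min\{1,\Lambda^2\theta^2\comi w^2\}$. Hence $|\Psi|\le C\Lambda^{2s}\comi w^3$.

Now move $v_*$ by $a$, where $|a|\le1$, and let $\tilde w=w-a$. Rotate $\sigma$ by the smallest rotation that takes $w/|w|$ to $\tilde w/|\tilde w|$. This preserves $\theta$. Since $v'-v=\frac12|w|(\sigma-w/|w|)$, it moves $v'$ by at most $C\theta|a|$. The kinetic factor changes by at most $|a|^\gamma$. Substituting $y=\Lambda\theta$, we find that $\Psi$ changes by at most
\[
C\Lambda^{2s}\comi w^3\Big(|a|^\gamma+\int_0^\infty\min\{1,y|a|,y^2\}\,\frac{dy}{y^{1+2s}}\Big)\le C\Lambda^{2s}\comi w^3|a|^\alpha .
\]
Here $\alpha=\min\{\gamma,s/2,(1-s)/2\}$, as one sees by splitting the integral at $y=|a|^{\pm1/4}$.

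By \eqref{weak}, $(Q(g,h),\psi)=\int g\Theta$ with $\Theta(v_*)=\int h\Psi\,dv$. Both $|\Theta|$ and its local $C^\alpha$ seminorm are bounded by $CM\Lambda^{2s}\comi{v_*}^3$. Mollify $\Theta$ at a scale $r\le1$ and cut it off at $|v_*|\sim1/r$. This changes $\int g\Theta$ by at most $CM^2\Lambda^{2s}r^\alpha$, and the new function has $H^1$ norm at most $CM\Lambda^{2s}r^{-6}$. If $\norm g_{H^{-1}_v}\le1$, choose $r=\norm g_{H^{-1}_v}^{1/7}$. Otherwise use the bound on $|\Theta|$. The lemma follows with $\vartheta=\alpha/7$.
\end{proof}

The last lemma is a quantitative form of a standard averaging argument \cite{GLPS,Bou}. Given $\delta>0$, we write
\[
\rms h=\Big(\frac1\delta\int_0^\delta\norm{h(t)}_{L^2}^2dt\Big)^{1/2},
\]
where the $L^2$ norm is taken in all the other variables.

\begin{lemma}\label{transport}
Suppose that $\CT f=S$ and $\norm{f(t)}_{L^2}+\norm{S(t)}_{L^2_xH^{-2s}_v}\le M_1$ on $(0,2\delta)$. For $\Lambda,N\ge1$ and $0<\delta'\le\delta$,
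\[
\rms{\one_{|\xi|\le\Lambda,\ |k|\ge N\Lambda/\delta'}\hat f}\le CM_1\big(N^{-1/2}+\delta'(N\Lambda)^{2s}\big).
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{duh}
\hat f(t,k,\xi)=\hat f(t+r,k,\xi-rk)-\int_0^r\hat S(t+r',k,\xi-r'k)\,dr'.
\end{equation}
Average this over $0<r<N\Lambda/|k|\le\delta'$. In the integral, the velocity frequency is at most $2N\Lambda$, which gives the second term of the estimate. For fixed $k$ and $\zeta$, the condition $|\zeta+rk|\le\Lambda$ holds for a fraction at most $2/N$ of the values of $r$. The Cauchy--Schwarz inequality and the change of variables $(t,\xi)\mapsto(t+r,\xi-rk)$ then give the first term.
\end{proof}

\section{From weak smallness to smallness in \texorpdfstring{$L^2$}{L2}}\label{sec3}

In this section and the next, $G$ is a reference solution, $q\ge2\ell_0$ and $\tau=M^{-9}$. We let $F$ be a regular solution on $[0,\tau]$ with $\norm{F(0)}_q\le M$, and we put $f=F-G$.

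Constants $C$ and $c$ may depend on the kernel, on $q$ and on $G$, but not on $M$ or $F$. We always take $M$ large in terms of these constants. The letter $\kappa$ denotes exponents that may change from line to line and depend \emph{only on $\gamma$ and $s$}. By \eqref{m1},
\begin{equation}\label{2M}
\norm{F(t)}_q\le2M,\qquad\norm{f(t)}_q\le3M\qquad\text{for }0\le t\le\tau .
\end{equation}

\begin{proposition}\label{L2}
There is $K$, depending only on $\gamma$, $s$ and $q$, such that $\norm{f(0)}_{H^{-1}}\le M^{-K}$ implies
\[
\norm{f(t)}_{L^2}^2\le CM^{5-2q}\qquad\text{for }\tau/4\le t\le\tau .
\]
\end{proposition}

\subsection{Energy and coercivity}
The difference satisfies
\begin{equation}\label{eqf}
\CT f=Q(F,f)+Q(f,G)=:S,\qquad\norm{S(t)}_{L^2_xH^{-2s}_v}\le CM^2,
\end{equation}
where we have used \eqref{He}. By \eqref{energy}, \eqref{He} and \eqref{2M}, and by splitting at $|v|=M$,
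\[
\frac d{dt}\norm f_{L^2}^2+\int D_F(f)\,dx\le CM\norm{\comi v^4f}_{L^2}^2\le CM^9\norm f_{L^2}^2+CM^{14-2q}.
\]
Since $\tau=M^{-9}$, it follows that for $0\le t_1\le t\le\tau$
\begin{equation}\label{gron}
\norm{f(t)}_{L^2}^2\le C\norm{f(t_1)}_{L^2}^2+CM^{5-2q},\qquad\int_0^\tau\!\!\int D_F(f)\,dxdt\le CM^2 .
\end{equation}

The function $G$ is continuous and $\rho_G\ge m_0$. By compactness, there are $c_G>0$ and finitely many pairs of functions $(\chi_1,\chi_2)$ in $C_c^\infty(\R^3;[0,1])$ with the following properties. The two members of each pair have disjoint supports. For every $(t,x)\in[0,1]\times\T^3$, some pair satisfies $\int\chi_iG\,dv\ge2c_G$ for $i=1,2$.

We call $(t,x)$ \emph{good} if some pair satisfies $\int\chi_iF\,dv\ge c_G$ for $i=1,2$, and \emph{bad} otherwise. At a bad point,
\begin{equation}\label{bad}
\int\chi f\,dv\le-c_G\quad\text{for one of these finitely many functions }\chi .
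\end{equation}
Let $\chi_M(v)$ be a standard cutoff that equals $1$ for $|v|\le M$ and vanishes for $|v|\ge2M$.

\begin{lemma}\label{coer}
At a good point, $\norm{\chi_Mu}_{H^s_v}^2\le M^\kappa\big(D_F(u)+\norm u_{L^2_v}^2\big)$ for all $u=u(v)$.
\end{lemma}

\begin{proof}
Let $(\chi_1,\chi_2)$ be the pair in the definition. Write $\chi_M=\zeta_1+\zeta_2$, where $|\zeta_i|+|\nabla\zeta_i|\le C$ and $\zeta_i$ is supported in $\{|v|\le2M\}$ at distance at least $c$ from $\operatorname{supp}\chi_i$. Fix $i$, and put $\zeta=\zeta_i$ and $g=\chi_iF$.

Let $v_*\in\operatorname{supp}\chi_i$. Since $|v'-v_*|\le|v-v_*|\le\sqrt2|v'-v_*|$, we have $c\le|v-v_*|\le CM$ whenever $v$ or $v'$ lies in $\operatorname{supp}\zeta$. From $\zeta'u'-\zeta u=\zeta'(u'-u)+u(\zeta'-\zeta)$ we deduce
\[
\iiint b\,g_*(\zeta'u'-\zeta u)^2\le CD_F(u)+CM^3\norm u_{L^2}^2 .
\]
We bound the left side from below by \eqref{ADVW}. For $0<|\xi|\le1$ and a suitable phase $\beta$,
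\[
\hat g(0)-|\hat g(\xi)|=\int g\,\big(1-\cos(v\cdot\xi-\beta)\big)\,dv\ge cM^{-2}|\xi|^2 .
\]
Indeed, the part of $\operatorname{supp}\chi_i$ where $\operatorname{dist}(v\cdot\xi-\beta,2\pi\mathbb Z)\le\epsilon|\xi|$ has measure at most $C\epsilon$. As $g\le2M$, this part carries less than half of the mass of $g$ when $\epsilon=c/M$.

Now $|\xi^-|=|\xi|\sin(\theta/2)$. For $|\xi|\ge1$, the angles $\theta\le1/|\xi|$ therefore contribute at least $cM^{-2}|\xi|^{2s}$ to the inner integral in \eqref{ADVW}. This bounds $\norm{\zeta_iu}_{H^s}$, and the lemma follows by summing over $i$.
\end{proof}

\subsection{Velocity averages and high frequencies}
Let $0<\delta\le\tau/4$, to be chosen later, and assume that
\begin{equation}\label{eps}
\norm{f(0)}_{H^{-1}}\le\delta^{3+\frac1{2s}}.
\end{equation}

\begin{lemma}\label{aver}
The function $n(t,x)=\norm{f(t,x,\cdot)}_{H^{-1}_v}$ satisfies $\rms n\le CM^2\delta^{1/16}$.
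\end{lemma}

\begin{proof}
The frequencies $|\xi|>\delta^{-1/8}$ contribute at most $CM\delta^{1/8}$. By Lemma \ref{transport} with $\Lambda=N=\delta^{-1/8}$ and $\delta'=\delta$, the frequencies with $|\xi|\le\delta^{-1/8}$ and $|k|\ge\delta^{-5/4}$ contribute at most $CM^2\delta^{1/16}$. For the remaining frequencies we use \eqref{duh} with $r=-t$. The velocity frequencies involved are at most $2\delta^{-1/4}$, so the contribution is at most $C\delta^{-5/4}\norm{f(0)}_{H^{-1}}+CM^2\delta^{1/2}$.
\end{proof}

With $\vartheta$ from Lemma \ref{weaknorm}, we define
\[
A=\delta^{-\vartheta/500},\qquad\Lambda_0=A\delta^{-\frac1{2s}},\qquad\Lambda=A^6\Lambda_0,\qquad k_0=\Lambda/\delta,
\]
and $\Omega=\{(k,\xi):|k|\le k_0,\ |\xi|\le\Lambda_0\}$.

\begin{lemma}\label{high}
We have $\rms{\one_{\Omega^c}\hat f}^2\le CM^{5-2q}+M^\kappa\big(\delta^{1/8}+A^{-2s}+A^{-1}\big)$.
\end{lemma}

\begin{proof}
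Consider first the frequencies $|\xi|>\Lambda_0$. We have $\norm{(1-\chi_M)f}_{L^2}^2\le CM^{5-2q}$. By \eqref{bad}, $n\ge c$ at bad points. Lemma \ref{aver} then shows that they fill a fraction at most $CM^4\delta^{1/8}$ of $(0,\delta)\times\T^3$, so they contribute at most $CM^6\delta^{1/8}$. By Lemma \ref{coer} and \eqref{gron}, the contribution of $\chi_Mf$ at good points is at most $\delta^{-1}\Lambda_0^{-2s}M^\kappa=A^{-2s}M^\kappa$.

For $|\xi|\le\Lambda_0$ and $|k|>k_0$, apply Lemma \ref{transport} with $\Lambda_0$ in place of $\Lambda$, $N=A$ and $\delta'=\delta A^{-5}$. Then $N\Lambda_0/\delta'=k_0$ and $\delta'(N\Lambda_0)^{2s}\le A^{-1}$, so the contribution is at most $CM^4A^{-1}$.
\end{proof}

\subsection{Low frequencies and Galilean averaging}

\begin{lemma}\label{low}
We have $\rms{\one_\Omega\hat f}^2\le M^\kappa\delta^{\vartheta/32}$.
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be smooth and even, supported in $\{|a|\le1/4\}\subset\R^3$, with integral $1$. For $a,e\in\operatorname{supp}\phi$ and any function $h$, set
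\[
h^{a,e}(t,x,v)=h\Big(t,\ x+\frac a{k_0}+\frac{te}\Lambda,\ v+\frac e\Lambda\Big),\qquad\psi=\iint f^{a,e}\phi(a)\phi(e)\,dade .
\]
Then $\hat\psi=\hat\phi(k/k_0)\hat\phi((\xi+tk)/\Lambda)\hat f$. For $t\le\delta$ the multiplier is at least $1/2$ on $\Omega$, so it suffices to bound $\norm{\psi(t)}_{L^2}$. Since $k_0\le\delta^{-2-1/(2s)}$, \eqref{eps} gives
\[
\norm{\psi(0)}_{L^2}\le Ck_0\norm{f(0)}_{H^{-1}}\le C\delta .
\]
We have $\nabla_vf^{a,e}=(\Lambda\nabla_e-tk_0\nabla_a)f^{a,e}$ and $tk_0\le\Lambda$. Integration by parts in $(a,e)$ therefore yields
\[
\norm{\nabla_v^j\psi}_q\le CM\Lambda^j,\qquad j=0,1,2 .
\]

The map $h\mapsto h^{a,e}$ commutes with $\CT$ and with $Q$. Writing $F^{a,e}=G+(G^{a,e}-G)+f^{a,e}$ in \eqref{eqf}, we obtain
\[
\CT\psi=Q(G,\psi)+\iint\Big[Q(f^{a,e},F^{a,e})+Q(G^{a,e}-G,f^{a,e})\Big]\phi(a)\phi(e)\,dade .
\]
Take the $L^2$ product with $\psi$. By \eqref{energy}, the first term contributes at most $CM^2$. To the other two we apply Lemma \ref{weaknorm} for each $x$, noting that $\norm{G^{a,e}-G}_{L^2_v}\le C/\Lambda\le C\delta^{1/2}$. H\"older's inequality then gives, for $t\le\delta$,
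\[
\norm{\psi(t)}_{L^2}^2\le C\delta^2+CM^2\delta+CM^3\,\delta\Lambda^{2s}\big(\rms n^\vartheta+\delta^{\vartheta/2}\big).
\]
Finally, $\delta\Lambda^{2s}\le A^{14}$ and $\frac1{16}-\frac{14}{500}>\frac1{32}$, so Lemma \ref{aver} completes the proof.
\end{proof}

\begin{proof}[Ending the proof of Proposition \ref{L2}]
Lemmas \ref{high} and \ref{low} give
\[
\rms f^2\le CM^{5-2q}+M^\kappa\delta^\lambda
\]
for some $\lambda=\lambda(\gamma,s)>0$. Choose $\delta=M^{-K_1}$, where $K_1\ge10$ and $\lambda K_1\ge\kappa+2q$. Put $K=(3+\frac1{2s})K_1$, so that \eqref{eps} holds. Then $\norm{f(t_1)}_{L^2}^2\le CM^{5-2q}$ for some $t_1\in(0,\delta)$, and \eqref{gron} concludes the proof.
\end{proof}

\section{From smallness in \texorpdfstring{$L^2$}{L2} to uniform smallness}\label{sec4}

We keep the setting of Section \ref{sec3}. No lower bound on $\rho_F$ is assumed in the following result.

\begin{proposition}\label{DG}
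There is $\kappa_*$, depending only on $\gamma$ and $s$, such that
\[
\sup_{\tau/4\le t\le\tau}\norm{f(t)}_{L^2}^2\le M^{-\kappa_*}\quad\Longrightarrow\quad|f|\le M^{-2}\ \text{ on }[\tau/2,\tau]\times\T^3\times\R^3 .
\]
\end{proposition}

For $n\ge1$ let $t_n=(1-2^{-n})\tau/2$. Let $\zeta_n(t)$ equal $1$ for $t\le t_n$, equal $0$ for $t\ge t_{n+1}$, and be affine in between. Define
\[
l_n(t)=(1-2^{-n})M^{-2}+3M\zeta_n(t),\qquad u_n=(|f|-l_n)_+,\qquad U_n=|\{u_n>0\}|,
\]
where the measure is taken in $(0,\tau)\times\T^3\times\R^3$. By \eqref{2M}, $u_n$ vanishes for $t\le t_n$ and for $|v|\ge M$. We extend it by zero to $t<0$. The sequence $U_n$ is nonincreasing.

In the next two lemmas $n$ is fixed, and we write
\[
u=u_n,\qquad U=U_n,\qquad Z=u^2,\qquad m(t,x)=\int Z\,dv,\qquad P=2^nM .
\]

\subsection{Energy estimates for the level sets}

\begin{lemma}\label{level}
We have
\begin{equation}\label{lev1}
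\sup_{t\le\tau}\int m\,dx+\norm Z_{L^2_{t,x,v}}^2+\iint\big(D_F(u)+m\big)\,dxdt\le P^\kappa U .
\end{equation}
Moreover, there is a function $g(t,x)\ge0$ with $\norm g_{L^1}\le P^\kappa U$ such that
\begin{equation}\label{lev2}
\Big|\int(\CT Z)\psi\,dv\Big|\le g(t,x)\norm\psi_{C^2}\qquad\text{for all }\psi\in C_c^2(\R^3).
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=\beta(f)$, where $\beta(y)=(|y|-l_n(t))_+^2$ is convex and of class $C^{1,1}$. We have
\[
\beta(f')-\beta(f)-\dot\beta(f)(f'-f)\ge(u'-u)^2 .
\]
Hence $\dot\beta(f)L_Ff=L_FZ-\Gamma$, where $\Gamma\ge0$ and $\int\Gamma\,dv\ge D_F(u)$. By \eqref{eqf} and \eqref{cancel},
\begin{equation}\label{eqZ}
\CT Z=Q(F,Z)-\Gamma+E,\qquad E=\dot\beta(f)\big(a_Ff+Q(f,G)\big)-a_FZ-2u\,\dot l_n .
\end{equation}
On $\{u>0\}$ we have $|v|\le M$. Thus \eqref{2M}, \eqref{p2} and \eqref{p5}, together with $|\dot l_n|\le C2^nM^{10}$, give $|E|\le P^\kappa\one_{u>0}$.

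Since $\int Q(F,Z)\,dv=0$, integration of \eqref{eqZ} bounds $\sup_t\int m\,dx$ and $\norm\Gamma_{L^1}$ by $P^\kappa U$. The other terms of \eqref{lev1} are bounded using $0\le Z\le9M^2\one_{u>0}$. By \eqref{weak} and Taylor's formula, $|(Q(F,Z),\psi)|\le CM^4m\norm\psi_{C^2}$. Therefore \eqref{lev2} holds with $g=CM^4m+\int(\Gamma+|E|)\,dv$.
\end{proof}

\subsection{A superlinear estimate for the averages}
The following lemma uses no coercivity.

\begin{lemma}\label{super}
For $0<\epsilon\le1$, we have $|\{(t,x):m>\epsilon\}|\le P^\kappa U^{1+1/36}\epsilon^{-3}$.
\end{lemma}

\begin{proof}
Take a Littlewood--Paley decomposition $m=m_{\le J}+\sum_{j>J}\Delta_jm$ in $x$. Here $\Delta_j$ is the convolution with the periodization $\mathcal K_j$ of $2^{3j}\mathcal K(2^j\cdot)$, where $\mathcal K$ is a Schwartz function with spectrum in an annulus. By \eqref{lev1},
\begin{equation}\label{lowm}
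\norm{m_{\le J}}_{L^\infty}\le2^{3J}P^\kappa U .
\end{equation}
Put $N_j=2^{j/12}$ and $r_j=2^{-j}N_j$. Average the identity
\[
Z(t,x,v)=Z(t-r,x-rv,v)+\int_0^r(\CT Z)(t-r',x-r'v,v)\,dr'
\]
over $0<r<r_j$, integrate in $v$ and apply $\Delta_j$. This gives $\Delta_jm=X_j+Y_j$, corresponding to the two terms on the right.

Up to a bounded multiplier supported in $|k|\sim2^j$, the Fourier coefficients of $X_j$ are $r_j^{-1}\int_0^{r_j}\hat Z(t-r,k,rk)\,dr$. As $Z$ is supported in $|v|\le M$, Plancherel's theorem on a line gives
\[
\int_\R|\hat Z(t,k,rk)|^2dr\le CM^2|k|^{-1}\norm{\hat Z(t,k,\cdot)}_{L^2}^2 .
\]
By the Cauchy--Schwarz inequality, $\norm{X_j}_{L^2_{t,x}}^2\le CM^2N_j^{-1}\norm Z_{L^2}^2$.

For $Y_j$, we apply \eqref{lev2} to $\psi(v)=\mathcal K_j(x-y-r'v)\chi_M(v)$. This gives
\[
|Y_j(t,x)|\le\int_0^{r_j}\!\!\int g(t-r',y)\,\norm{\mathcal K_j(x-y-r'\cdot)\chi_M}_{C^2}\,dydr'.
\]
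Since $2^jr'\le N_j$, the integral in $x$ of the $C^2$ norm is at most $CN_j^2(MN_j)^3$. Hence $\norm{Y_j}_{L^1_{t,x}}\le CM^32^{-j/2}\norm g_{L^1}$. Summing over $j>J$, we obtain
\[
\Big\|\sum_{j>J}X_j\Big\|_{L^2}^2+\Big\|\sum_{j>J}Y_j\Big\|_{L^1}\le2^{-J/12}P^\kappa U .
\]
We may assume $U>0$. Let $J\ge0$ be the largest integer for which the right side of \eqref{lowm} is at most $\epsilon/3$. Chebyshev's inequality gives
\[
|\{m>\epsilon\}|\le P^\kappa U(U/\epsilon)^{1/36}\epsilon^{-2}.
\]
If there is no such $J$, then $\epsilon\le3P^\kappa U$, and the same bound follows from $|\{m>\epsilon\}|\le P^\kappa U/\epsilon$.
\end{proof}

\begin{proof}[Ending the proof of Proposition \ref{DG}]
By Chebyshev's inequality, $U_1\le4M^{4-\kappa_*}$, which is at most $1$ if $\kappa_*\ge5$. We claim that
\begin{equation}\label{rec}
U_{n+1}\le(2^nM)^\kappa U_n^{1+\lambda},\qquad\lambda=s/324 .
\end{equation}
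We may assume $U=U_n>0$. On $\{u_{n+1}>0\}$ we have $t>t_{n+1}$ and $u_n>d:=2^{-n-1}M^{-2}$. Put $\epsilon=U^{1/216}$.

For $t>t_{n+1}$ we have $u_n\ge|f|-M^{-2}$. By \eqref{bad}, it follows that $m\ge c_1>0$ at every bad point with $t>t_{n+1}$. If $\epsilon\ge c_1$, then $U\ge c$, and \eqref{rec} follows from $U_{n+1}\le U_n$. So we may assume $\epsilon<c_1$. Then \emph{every point with $t>t_{n+1}$ and $m\le\epsilon$ is good}.

At such a point, let $V=|\{v:u_n>d\}|$. We have $V\le\epsilon d^{-2}$. The embedding $H^s\subset L^{6/(3-2s)}$ gives $V^{1-2s/3}\le Cd^{-2}\norm{u_n}_{H^s_v}^2$. By Lemma \ref{coer},
\[
V\le P^\kappa\epsilon^{2s/3}\big(D_F(u_n)+m\big).
\]
At all other points we use $V\le CM^3$. Lemmas \ref{level} and \ref{super} now give
\[
U_{n+1}\le P^\kappa\epsilon^{2s/3}U+CM^3|\{m>\epsilon\}|\le P^\kappa\big(U^{1+s/324}+U^{1+1/72}\big),
\]
which proves \eqref{rec}.

If $\kappa_*$ is large in terms of $\kappa$ and $\lambda$, then \eqref{rec} implies $U_n\to0$. Since $l_n\le M^{-2}$ on $[\tau/2,\tau]$, the proposition follows.
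\end{proof}

\section{Global existence and regularity}\label{sec5}

We now fix $q\ge2\ell_0$ with $2q-6\ge\kappa_*$. This is possible because $\kappa_*$ does not depend on $q$. We take $K\ge4$ as in Proposition \ref{L2}, and we put $\ell=q/2$.

\begin{lemma}\label{stab}
For every Maxwellian $\mu$ and every $\eta>0$ there is $\eta'>0$ with the following property. If $F$ is a regular solution on $[t_0,T)$ and $\norm{F(t_0)-\mu}_\ell\le\eta'$, then $\norm{F(t)-\mu}_\ell\le\eta$ on $[t_0,T)$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is so small that $\norm{F-\mu}_\ell\le\eta$ implies \eqref{H} and $\int|F-\mu|\,dv\le\rho_F$. If $\eta'$ is small, Lemma \ref{max} gives $\norm{F(t)-\mu}_\ell\le\eta/2$ for $t\le t_0+1$.

Suppose that the value $\eta$ is first reached at a time $t_1>t_0+1$. By Proposition \ref{IS}, $\norm{F(t_1)}_{2\ell}$ and $\norm{\nabla_{x,v}F(t_1)}_0$ are bounded independently of $\eta'$ and $t_1$. By the $H$-theorem and the conservation laws, $\mathcal H(F(t_1)|\mu)\le\mathcal H(F(t_0)|\mu)$. By dominated convergence, the right side tends to zero with $\eta'$, uniformly in $F$. The Csisz\'ar--Kullback inequality and interpolation then give $\norm{F(t_1)-\mu}_\ell<\eta$ for small $\eta'$. This is a contradiction.
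\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
The first estimate follows from \eqref{m1}. Suppose that $T>\tau$. Propositions \ref{L2} and \ref{DG} give $|f(\tau)|\le M^{-2}$. Together with \eqref{2M}, this yields
\[
\norm{f(\tau)}_\ell\le(3/M)^{1/2}.
\]
By Proposition \ref{IS}, $G$ is bounded in the Schwartz space on $[0,\infty)$ and converges to a Maxwellian $\mu$. Let $\eta'\le\eta$ be given by Lemma \ref{stab} for $\mu$ and $\eta/2$. Choose $T_G\ge1$ such that $\norm{G(t)-\mu}_\ell\le\eta'/2$ for $t\ge T_G$.

As long as $\norm f_\ell$ stays below a small constant that depends on $G$, we have $\int|f|\,dv\le m_0/2\le\rho_F$ and $\norm F_8\le C$. Lemma \ref{max} then gives $\frac d{dt}\norm f_\ell\le C\norm f_\ell$, with $C$ independent of $M$. For large $M$, a continuity argument yields
\[
\norm{f(t)}_\ell\le e^{CT_G}(3/M)^{1/2}\le\eta'/2\qquad\text{for }\tau\le t\le T_G,\ t<T .
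\]
If $T>T_G$, then Lemma \ref{stab} gives $\norm{F(t)-\mu}_\ell\le\eta/2$ for $T_G\le t<T$. Hence $\norm{f(t)}_\ell\le\eta$ for these times too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eta$ is so small that $\norm{F-G}_\ell\le\eta$ implies hydrodynamic bounds for $F$. By Propositions \ref{local} and \ref{IS}, a regular solution can be continued beyond any finite time near which it has hydrodynamic bounds.

(a) Let $G_0(v)\ge0$ be a nonzero Schwartz function. By uniqueness, its local solution is independent of $x$. The conservation laws and the $H$-theorem give \eqref{H}. Hence the solution is global, and it is a reference solution.

(b) Let $F_0$ be Schwartz and positive, and let $[0,T)$ be the maximal interval of existence. We first show that $T>\tau$. Fix $\chi\in C_c^\infty(\{|v|<1\};[0,1])$ with $\chi=1$ for $|v|\le1/2$. Choose $\epsilon>0$ such that $F_0>\epsilon\chi$. We claim that, for a large constant $C_1$,
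\[
F>\epsilon(\chi-C_1Mt)\qquad\text{for }t\le\tau,\ t<T .
\]
At a first contact point we have $|v|<1$, because $F\ge0$, and $\CT F\le-\epsilon C_1M$. On the other hand, \eqref{cancel} and \eqref{p2} give $\CT F\ge L_FF\ge\epsilon L_F\chi\ge-\epsilon CM$ there. This proves the claim.

Thus $\rho_F\ge c\epsilon$ for these times. Together with $\norm F_q\le2M$, this gives \eqref{H}, so $T>\tau$. After the time $\tau$, Theorem \ref{apriori} gives hydrodynamic bounds. Hence $T=\infty$. Uniqueness is part of Proposition \ref{local}, and convergence is part of Proposition \ref{IS}.

(c) Let $F_0$ be measurable. By truncation, mollification and the addition of a small Maxwellian, we obtain positive Schwartz data $F_0^j\to F_0$ in $L^2$ with $\norm{F_0^j}_q\le2M$. We replace $K$ by $K+1$ in \eqref{data} and increase $M_0$. Then, for large $j$, step (b) applies to $F_0^j$ with amplitude $2M$ and the original exponent.

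The resulting solutions satisfy $\norm{F^j}_q\le4M$ on $[0,M^{-9}]$, by \eqref{m1}. They also satisfy $\norm{F^j-G}_\ell\le\eta$ for $t\ge(2M)^{-9}$. Along a subsequence they converge weakly-$*$ to a function $F$.

The convergence is strong in $L^2((0,T)\times\T^3;H^{-1}_v)$ for every finite $T$. Indeed, the large frequencies $\xi$ are uniformly small in this norm, and Lemma \ref{transport} controls the large frequencies $k$. On bounded sets of frequencies, $\widehat{F^j}$ is equicontinuous in $(t,\xi)$, by the equation and the decay in $v$. Lemma \ref{weaknorm} now gives $Q(F^j-F,F^j)\to0$ in distributions. Also $Q(F,F^j)\to Q(F,F)$, by \eqref{weak} and weak convergence. Hence $F$ is a weak solution, and it conserves mass, momentum and energy.

By Proposition \ref{IS}, the $F^j$ are bounded in the Schwartz space for $t\ge M^{-9}$. The same proposition, applied to $F$, completes the proof of (i).

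In case (ii), the $F_0^j$ have a common positive lower bound on a smaller ball. Proposition \ref{HST} gives \eqref{H} on $[t_0,M^{-9}]$ for every $t_0>0$, uniformly in $j$. Proposition \ref{IS} then shows that $F$ is regular on $(0,\infty)$. In case (iii) we take for $F$ the solution of step (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The Csisz\'ar--Kullback inequality gives $\norm{F_0-\mu}_{L^1}^2\le CM\mathcal H(F_0|\mu)$. Therefore $\norm{F_0-\mu}_{L^2}^4\le CM^{3-5K}$. Since $K\ge4$, \eqref{data} holds with $G=\mu$.

(b) Take $M=N^{1/(K+2)}$. All the nonzero spatial modes of $F_0$ have $|k|\ge N$. Hence $\norm{F_0-G_0}_{H^{-1}}\le CM/N\le M^{-K}$.

(c) Let $G_0$ be the average of $g$ in $x$, let $N=\lfloor1/\nu\rfloor$, and put $\tilde F_0=\nu Ng(Nx,v)$. Then $\norm{\tilde F_0}_q\le\norm g_q$ and $\norm{\tilde F_0-G_0}_{H^{-1}}\le C/N$. For a fixed large $M$ and small $\nu$, Theorem \ref{main}(iii) gives a global regular solution $\tilde F$. By uniqueness it has period $2\pi/N$ in each space variable. The function $N^{-1}\tilde F(t/N,x/N,v)$ is the required solution.
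\end{proof}

\section{Appendix}\label{secapp}

Local existence theorems for hard potentials can be found in \cite{HJ,LLX}. We give a short proof of the version used above, in the Schwartz class, based on Lemma \ref{point}.

\begin{proposition}\label{local}
Let $s<1/2$ and let $F_0\ge0$ be Schwartz. Then \eqref{B} has a unique regular solution on an interval $[0,T]$. The time $T>0$ depends only on the kernel and on an upper bound for $\norm{F_0}_{\ell_0^*}+\norm{\nabla_{x,v}F_0}_{\ell_0}$.
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{m2}. For existence, consider the bounded kernel \eqref{trunc} with $n<\infty$. By \eqref{Car1} and \eqref{p1}, its collision operator satisfies
\[
\norm{Q(g,h)}_\ell\le C_{n,\ell}\big(\norm g_\ell\norm h_8+\norm g_8\norm h_\ell\big),\qquad\ell\ge8,
\]
and the same bound holds for the gain and loss terms separately. The operator also obeys the Leibniz rule in $x$ and $v$. The usual iteration for cutoff kernels therefore gives a nonnegative regular solution $F$, which exists as long as $\norm F_8$ is bounded. It remains to find estimates that are uniform in $n$.

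Put $N_{j,\ell}=\max_{|\alpha|=j}\norm{\partial_{x,v}^\alpha F}_\ell$. By \eqref{m1}, $N_{0,\ell_0}$ is bounded on an interval that depends only on $\norm{F_0}_{\ell_0}$. The same inequality then bounds every $N_{0,\ell}$ on that interval.

For $|\alpha|=j\ge1$, the function $u=\partial^\alpha F$ satisfies
\[
\CT u=Q(F,u)+Q(u,F)+\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\partial^\beta F,\partial^{\alpha-\beta}F)+[v\cdot\nabla_x,\partial^\alpha]F .
\]
The commutator is a sum of derivatives of order $j$. Let $\ell\ge\ell_0$, and consider a point where $\pm u=N_{j,\ell}W_\ell$. We use \eqref{p3} for $\pm Q^\flat(F,u)$ and \eqref{p1} for $Q^\sharp(u,F)$. The terms containing $\rho_F\varphi$ then have a nonpositive sum. All the other collision terms are bounded by \eqref{p4} and \eqref{p5}. This gives
\begin{align*}
\frac d{dt}N_{j,\ell}\le{}&CN_{j,\ell}(1+N_{0,\ell+1})+CN_{j,8}(N_{1,\ell}+N_{0,\ell^*})\\
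&+C\sum_{i=1}^{j-1}N_{i,\ell+1}\big(N_{j-i+1,\ell}+N_{j-i,\ell^*}\big),
\end{align*}
with $C$ depending on $j$ and $\ell$ but not on $n$.

For $j=1$ and $\ell=\ell_0$ this is a Riccati inequality. It bounds $N_{1,\ell_0}$ on an interval $[0,T]$ as in the statement. For $j=1$ and larger $\ell$, and then inductively for $j\ge2$, the inequality is linear in $N_{j,\ell}$ with bounded coefficients. Thus all the $N_{j,\ell}$ are bounded on $[0,T]$, uniformly in $n$. The time derivatives are bounded through the equation, by \eqref{p2} and \eqref{p5}. The Arzel\`a--Ascoli theorem now allows us to let $n\to\infty$.
\end{proof}

\end{document}
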